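\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremIntro}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}[2]{\left<#1,#2\right>}
\newcommand{\abs}[1]{\left|#1\right|}
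\newcommand{\norme}[1]{\left\|#1\right\|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Underdetermined convex elliptic equations]{Underdetermined Convex Elliptic Equations:\\
Prescribed $\sigma_k$-Curvature and\\ a Calabi--Yau Theorem on Hypercomplex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a closed manifold of dimension $n \geq 3$ carry a metric whose Schouten tensor lies in the positive or in the negative G\aa rding cone $\Gamma_k$, with $2 \leq k \leq n$. We show that it carries a smooth metric of the same kind with any prescribed positive $\sigma_k$-curvature, in particular a constant one. We also prove the Calabi--Yau theorem for quaternionic Gauduchon metrics, and for quaternionic balanced metrics in real dimension at least $12$, on arbitrary compact hypercomplex manifolds. Both results come from one theorem on underdetermined equations defined, following Delloque, by a family of convex elliptic hypersurfaces: if the hypersurfaces are strictly convex, every sub-solution is a $\cC^1$ limit of smooth solutions.
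\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\textbf{Motivations.}} This article solves two existence problems for special metrics. Both are usually approached by deforming a metric with one unknown function. This leads to concave Hessian equations for which some of the \textit{a priori} estimates are missing.

The first problem is Riemannian. Let $(X,g)$ be a closed manifold of dimension $n \geq 3$, with Schouten tensor
$$
A_g = \frac{1}{n-2}\left(\Ric_g - \frac{R_g}{2(n-1)}\,g\right).
$$
Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues and let $\Gamma_k = \{\sigma_1 > 0,\ldots,\sigma_k > 0\}$. We call $g$ \textit{$k$-positive} if $g^{-1}A_g \in \Gamma_k$ everywhere, and \textit{$k$-negative} if $-g^{-1}A_g \in \Gamma_k$ everywhere. Its \textit{$\sigma_k$-curvature} is then the positive function $\sigma_k(\pm g^{-1}A_g)$. If $X$ has such a metric, does it have one of constant $\sigma_k$-curvature? Which functions occur as $\sigma_k$-curvatures?

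For $k = 1$, the answers are due to Kazdan and Warner \cite{KW}. Their proof applies the implicit function theorem in $W^{2,p}$, which requires the curvature to be affine in the second derivatives of the metric. For $k \geq 2$ there are perturbative results, see \cite{CLY}, and the global results come from Viaclovsky's $\sigma_k$-Yamabe problem \cite{Via}, where the conformal class is fixed. In the positive cone, this problem is solved for locally conformally flat metrics \cite{GuanWang}\cite{LiLi}, for $k = 2$ \cite{CGY}\cite{GeWang}\cite{ShTW} and for $k \geq n/2$ \cite{GV07}\cite{LN14}. In the other cases it is not variational \cite{BG}. In the negative cone, Gursky and Viaclovsky \cite{GV03} solved it for modified Schouten tensors. For $A_g$ itself the second order estimate is missing, and on manifolds with boundary solutions may fail to be differentiable \cite{LN21}. To our knowledge, the existence of a smooth metric of constant $\sigma_k$-curvature was open in the positive cone for $3 \leq k < n/2$, and in the negative cone for every $k \geq 2$.

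The second problem comes from hypercomplex geometry. On a compact hypercomplex manifold of real dimension $4n$, a hyperhermitian metric is given by a $(2,0)$-form $\Omega$. It is \textit{HKT} if $\partial\Omega = 0$, \textit{quaternionic balanced} if $\partial\Omega^{n-1} = 0$, and \textit{quaternionic Gauduchon} if $\partial\partial_J\Omega^{n-1} = 0$, see \cite{GLV}\cite{FG}. The Calabi--Yau problem asks to prescribe $\Omega^n$, up to a constant factor, within each of these classes. For HKT metrics it was posed by Alesker and Verbitsky \cite{AV}; see \cite{DS}\cite{GTV}\cite{GeV2} for progress. For quaternionic Gauduchon metrics, it is the analogue of the conjecture of Gauduchon proved by Sz\'ekelyhidi, Tosatti and Weinkove \cite{SzTW}. The quaternionic balanced and Gauduchon problems were solved by Gentili and Zhang \cite{GZ} when there is a compatible flat hyperk\"ahler metric, and by Fu, Xu and Zhang \cite{FXZ} when there is a compatible hyperk\"ahler metric; see also \cite{GeV1}. We know of no earlier result on general hypercomplex manifolds.

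\paragraph{\textbf{Strictly convex elliptic hypersurfaces.}} Delloque \cite{Del} proposed to describe a Hessian equation by the hypersurface that the Hessian must reach, and to recover a concave function from this hypersurface by translating it along a positive direction. We apply this idea to equations whose unknown is a section of a vector bundle.

Let $X$ be a closed connected Riemannian manifold of dimension at least $2$. Let $E$ and $G$ be Euclidean vector bundles over $X$ with connections. Let $\Gamma \subset E$ be an open set whose fibres $\Gamma_x$ are cones, and let $\II$ be a smooth section of $\Gamma$. The next definition is the strictly convex case of the one in \cite{Del}.

\begin{definition}\label{DEF:H}
A \textit{family of strictly convex $\Gamma$-elliptic hypersurfaces} is a smooth hypersurface $\bH \subset E$, transverse to the fibres, such that for every $x \in X$:
\begin{enumerate}
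\item $H_x = \bH \cap E_x$ is non-empty and is the boundary of a closed convex set $H_x^+$ with non-empty interior;
\item the inner unit normals $N$ of $H_x$ satisfy $\scal{N}{Q} > 0$ for all $Q \in \overline{\Gamma_x}\setminus\{0\}$;
\item the second fundamental form of $H_x$ is positive definite.
\end{enumerate}
\end{definition}

We consider quasilinear operators from sections of $G$ to sections of $E$,
\begin{equation}\label{EQ:D}
\cD\gamma = S(\gamma)\nabla^2\gamma + S'(\gamma,\nabla\gamma),
\end{equation}
where $S$ and $S'$ are smooth, may depend on $x$, and $S(\gamma)$ is linear. For $\gamma \in G_x$ and $\xi \in T_x^*X$, the symbol is the linear map $S_\gamma(\xi) : G_x \to E_x$, $v \mapsto S(\gamma)(\xi \otimes \xi \otimes v)$.

\begin{definition}\label{DEF:D}
The operator $\cD$ is \textit{underdetermined $\Gamma$-elliptic} if the following hold.
\begin{enumerate}
\item[(A1)] There is a smooth section $\alpha_*$ of $G$ such that $S_\gamma(\xi)\alpha_*(x) \in \overline{\Gamma_x}\setminus\{0\}$ for all $x$, all $\gamma \in G_x$ and all $\xi \neq 0$.
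\item[(A2)] For every $x$, there is $\xi \in T_x^*X$ such that $S_0(\xi)$ has rank at least $2$.
\end{enumerate}
\end{definition}

The equation is
\begin{equation}\label{EQ:main}
\cD\gamma(x) \in H_x \quad \textrm{for all } x \in X,
\end{equation}
and we call $\gamma$ a \textit{sub-solution} if $\cD\gamma(x) \in H_x^+$ for all $x$.

\paragraph{\textbf{Main results.}} Our first theorem answers both questions on the $\sigma_k$-curvature.

\begin{theoremIntro}\label{THEI:sigma}
Let $X$ be a closed connected manifold of dimension $n \geq 3$ and let $2 \leq k \leq n$. Let $g_0$ be a $k$-positive metric and let $f$ be a smooth positive function.
\begin{enumerate}
\item There is a smooth $k$-positive metric with $\sigma_k$-curvature $f$, in the path component of $g_0$ among $k$-positive metrics.
\item There is a sequence of smooth $k$-positive metrics with $\sigma_k$-curvature $f$, bounded in $\cC^2$ and converging to $g_0$ in $\cC^1$, if and only if $f$ is everywhere at most the $\sigma_k$-curvature of $g_0$.
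\end{enumerate}
The same statements hold for $k$-negative metrics.
\end{theoremIntro}

The conformal class changes, so this does not solve the $\sigma_k$-Yamabe problem. It does show that the classes in which that problem has a smooth solution are $\cC^1$-dense among the classes of $k$-positive, or of $k$-negative, metrics.

\begin{theoremIntro}\label{THEI:quat}
Let $\Omega_0$ be a hyperhermitian metric on a compact connected hypercomplex manifold of real dimension $4n \geq 8$. Let $f$ be a smooth real function and let $b \leq -\max f$. There is a smooth hyperhermitian metric $\Omega$ with
$$
\Omega^n = e^{f+b}\,\Omega_0^n,
$$
such that $\Omega^{n-1} - \Omega_0^{n-1}$ is $\partial\partial_J$-exact if $n \geq 3$, and is the sum of a $\partial$-exact and a $\partial_J$-exact form if $n = 2$.

In particular, if $\Omega_0$ is quaternionic Gauduchon, so is $\Omega$. If $n \geq 3$ and $\Omega_0$ is quaternionic balanced, so is $\Omega$.
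\end{theoremIntro}

As a consequence, every compact HKT manifold with Obata holonomy in $\mathrm{SL}(n,\mathbb{H})$, $n \geq 3$, has a hyperhermitian metric that is balanced and Chern--Ricci flat for all the complex structures (Proposition \ref{PRO:SL}). The conjecture of \cite{AV} predicts such a metric that is also HKT. We do not obtain this last property.

Both theorems follow from a general result, in which $\bH$ need not have any symmetry.

\begin{theoremIntro}\label{THEI:general}
Let $\bH$ be a family of strictly convex $\Gamma$-elliptic hypersurfaces and let $\cD$ be underdetermined $\Gamma$-elliptic. Then $0$ is a sub-solution if and only if there is a sequence of smooth solutions of \eqref{EQ:main} that is bounded in $\cC^2$ and converges to $0$ in $\cC^1$.
\end{theoremIntro}

\begin{remark}
Strict convexity is needed. Indeed, point 2 of Theorem \ref{THEI:sigma} fails for $k = 1$, because the total scalar curvature is continuous for the $\cC^1$ topology. Condition (A2) is also needed. The K\"ahler Monge--Amp\`ere equation satisfies all the other assumptions, and its solutions have a fixed total volume.
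\end{remark}

\paragraph{\textbf{Method.}} Let $F$ be Delloque's function, whose level sets are the translates of $\bH$ along $\II$. We lower $F(\cD\gamma)$ to $0$ in finitely many steps. Each step adds a fast oscillation, under which $\cD\gamma$ runs along a loop in a lower level set (Section \ref{SEC:convex}). This is the corrugation of convex integration \cite{Nash}\cite{Gro}. It is related to Lohkamp's results on decreasing the scalar curvature \cite{Loh}; see also \cite{ART}. For form-type equations, Fu, Wang and Wu \cite{FWW} used oscillations in one variable to lower the volume of balanced metrics on complex tori.

Corrugations only give approximate solutions, and iterating them destroys smoothness. The new point is a way to make each step exact (Section \ref{SEC:oscillation}). We linearise the equation in the directions $u\alpha$, where $u$ is a function and $\alpha$ is close to $\alpha_*$, and we add to $\alpha$ a large multiple of the oscillation itself. By concavity of $F$, this makes the zero order coefficient negative, much as a sub-solution provides a barrier in \cite{Guan}. The maximum principle then gives an inverse that is bounded independently of the frequency. A two-scale expansion, as in periodic homogenisation \cite{BLP}, and a fixed point argument complete the step. The three theorems are proved in Section \ref{SEC:existence}.

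\section{Convex geometry}\label{SEC:convex}

We fix $\bH$ as in Definition \ref{DEF:H}. Differentials of functions on vector bundles are always taken along the fibres. We write $\T = \R/2\pi\mathbb{Z}$.

\subsection{The function \texorpdfstring{$F$}{F}}

The following function is the function $F_I$ of \cite{Del}. We include a short proof of its properties.

\begin{lemma}\label{LEM:F}
For every $A \in E_x$, there is a unique real number $F(A)$ such that $A - F(A)\II \in H_x$. The function $F : E \to \R$ is smooth, it is concave on each fibre, and $H_x^+ = E_x \cap \{F \geq 0\}$. Moreover,
\begin{enumerate}
\item $dF(A)Q > 0$ for all $Q \in \overline{\Gamma_x}\setminus\{0\}$,
\item $d^2F(A)(V,V) < 0$ whenever $V \neq 0$ and $dF(A)V = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N(B)$ be the inner unit normal at $B \in H_x$. Since $\Gamma_x$ is open, there is $c > 0$ such that $\II - cN(B) \in \Gamma_x$ for all $B$. Hence $\scal{N(B)}{\II} \geq c$. Set
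$$
F(A) = \inf_{B \in H_x} \frac{\scal{N(B)}{A - B}}{\scal{N(B)}{\II}}.
$$
For any $B_0 \in H_x^+$ we have $F(A) \geq -\abs{A - B_0}/c$, so $F$ is finite. It is concave, and $F(A + t\II) = F(A) + t$. The set $H_x^+$ is the intersection of its supporting half-spaces, so it equals $\{F \geq 0\}$. Its boundary is therefore $\{F = 0\}$, which gives existence and uniqueness.

The direction $\II$ is transverse to $\bH$, so $F$ is smooth by the implicit function theorem. The level set of $F$ through $A$ is a translate of $H_x$, and $dF(A)\II = 1$. Thus $dF(A)$ is a positive multiple of an inner normal of $H_x$, and the restriction of $-d^2F(A)$ to $\ker dF(A)$ is a positive multiple of the second fundamental form.
\end{proof}

\subsection{Loops in a level set}

We now write a point as the mean of a loop contained in a lower level set. The first step of the proof is the projection along a direction $Q \in \overline{\Gamma}$, which \cite{Del} uses to describe $\cC$-sub-solutions.

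\begin{lemma}\label{LEM:loop}
Let $A$, $Q$, $B$ in a common fibre $E_x$, and $s \in \R$, depend smoothly on a parameter in a manifold $Y$. Assume that $Q \in \overline{\Gamma_x}\setminus\{0\}$ and $B \notin \R Q$. There is a smooth map $a$ on $Y \times \T$, with values in the plane spanned by $B$ and $Q$, which has zero mean on $\T$, vanishes where $s = 0$, and satisfies
\begin{equation}\label{EQ:loop}
F(A + a) = F(A) - s^2, \qquad dF(A + a)\,a \leq -s^2.
\end{equation}
\end{lemma}
\begin{proof}
By concavity, $F(A) \leq F(A + a) - dF(A + a)a$. So the inequality in \eqref{EQ:loop} follows from the equality. We construct $a$ in three steps.\\

\noindent\textbf{Step 1:} Projecting along $Q$.

Along any line of direction $Q$, the function $F$ is concave and has a positive derivative, so it tends to $-\infty$ in the direction $-Q$. There is thus a unique $\tau \geq 0$ with $F(A - \tau Q) = F(A) - s^2$, and $\tau$ is smooth on $Y$. Moreover $\tau = s^2\kappa^2$, where
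$$
\kappa = \left(\int_0^1 dF(A - \vartheta\tau Q)Q \, d\vartheta\right)^{-1/2}
$$
is smooth and positive. Set $A' = A - \tau Q$ and $T = B - \frac{dF(A')B}{dF(A')Q}\,Q$, so that $dF(A')T = 0$.\\

\noindent\textbf{Step 2:} Parametrising the level curve.

Let $W$ be the set of all $b \in \R$ for which the equation $F(A' + bT + cQ) = F(A')$ has a solution $c$. This solution is unique, and we call it $\psi(b)$. The set $W$ is the projection of the convex set $\{(b,c) \mid F(A' + bT + cQ) \geq F(A')\}$, so it is an interval. By the implicit function theorem, $W$ is open and $\psi$ is smooth, jointly with the parameters. We have $\psi(0) = \psi'(0) = 0$. Differentiating twice gives
$$
\psi''\,dF\,Q = -d^2F(V,V), \qquad V = T + \psi'Q \in \ker dF\setminus\{0\},
$$
so $\psi'' > 0$ by Lemma \ref{LEM:F}.

The function $\psi$ tends to $+\infty$ at both ends of $W$. At an infinite end, this follows from convexity. If $\psi$ were bounded near a finite end, this end would belong to $W$ by continuity of $F$, whereas $W$ is open.

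Write $\psi(b) = b^2\psi_1(b)$ with $\psi_1$ smooth and positive. Then $b \mapsto b\sqrt{\psi_1(b)}$ is a diffeomorphism from $W$ onto $\R$. Its inverse has the form $\varrho \mapsto \varrho\,\ell(\varrho)$, where $\ell$ is positive and smooth on $Y \times \R$. Hence
$$
F\big(A' + \varrho\,\ell(\varrho)\,T + \varrho^2Q\big) = F(A) - s^2 \quad \textrm{for all } \varrho \in \R.
$$
We take $\varrho = \sqrt{2}\,s\kappa\cos\theta$. As $\varrho^2 - \tau = \tau\cos 2\theta$, the loop
$$
\tilde{a}(\theta) = \sqrt{2}\,s\kappa\cos\theta\;\ell(\sqrt{2}\,s\kappa\cos\theta)\,T + \tau\cos(2\theta)\,Q
$$
satisfies $F(A + \tilde{a}) = F(A) - s^2$. It vanishes where $s = 0$.\\

\noindent\textbf{Step 3:} Cancelling the mean.

For $\lambda \in \R$, let $\mu_\lambda(\theta) = 1 + \tanh(\lambda\cos\theta) > 0$. The function $\mu_\lambda - 1$ changes sign under $\theta \mapsto \theta + \pi$. Therefore $\int_\T \mu_\lambda = 2\pi$ and $\int_\T \cos(2\theta)\mu_\lambda = 0$. The function
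$$
\lambda \longmapsto \int_\T \cos\theta\;\ell(\sqrt{2}\,s\kappa\cos\theta)\,\mu_\lambda(\theta) \, d\theta
$$
has a positive derivative, a negative limit at $-\infty$ and a positive limit at $+\infty$. It has a unique zero $\lambda$, which is smooth on $Y$. For this value, $\int_\T \tilde{a}\,\mu_\lambda = 0$. The map $\theta \mapsto t = \int_0^\theta \mu_\lambda$ is a diffeomorphism of $\T$, and $a(t) = \tilde{a}(\theta)$ is the required loop.
\end{proof}

\section{Oscillating solutions}\label{SEC:oscillation}

From now on $\cD$ is underdetermined $\Gamma$-elliptic. We write $j^2\gamma = (\gamma,\nabla\gamma,\nabla^2\gamma)$. For a triple $z = (z_0,z_1,z_2)$ of the same type, we set
$$
D(z) = S(z_0)z_2 + S'(z_0,z_1), \qquad p(z) = F(D(z)).
$$
Equation \eqref{EQ:main} reads $P(\gamma) = 0$, where $P(\gamma) = p(j^2\gamma)$. The linearisation of $P$ at $\gamma$ is $L_\gamma\Phi = dp(j^2\gamma)\,j^2\Phi$.

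\subsection{Charts and profiles}

Let $r > 0$. An \textit{$r$-chart} is an open set $U \subset X$, with a smooth function $\varphi$ and a smooth section $\beta$ of $G$ on $U$, such that
$$
Q = S_{z_0}(d\varphi)\alpha_* \quad \textrm{and} \quad B = S_{z_0}(d\varphi)\beta
$$
are linearly independent whenever $z_0 \in G|_U$ and $\abs{z_0} < 2r$. By (A1), (A2) and compactness, $X$ is covered by finitely many $r$-charts when $r$ is small.

In an $r$-chart, we apply Lemma \ref{LEM:loop} with the parameters $(z,s)$, where $\abs{z_0} < 2r$, and with $A = D(z)$. The loop can be written uniquely as
\begin{equation}\label{EQ:v}
a = S_{z_0}(d\varphi)\,v(z,s,t),
\end{equation}
with $v$ in the plane spanned by $\alpha_*$ and $\beta$. The map $v$ is smooth, has zero mean in $t$ and vanishes where $s = 0$.

For the rest of this section, we fix an $r$-chart, smooth sections $\gamma$ and $\alpha$ of $G$ with $\abs{\gamma} \leq r$, and a smooth function $s$ with compact support $K \subset U$. Constants may depend on these data, but not on the small parameter $\delta$ introduced below. The symbol $\mathrm{O}(\delta)$ refers to the $\cC^0$ norm.

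We write $v(x,t)$ for $v(j^2\gamma(x),s(x),t)$, and similarly for $a$. Let $w(x,t)$ be the solution of $\partial_t^2w = v$ with zero mean on $\T$. We extend $v$, $a$ and $w$ by zero outside $K$. Set
$$
\bar{z}(x,t) = j^2\gamma(x) + (0,0,d\varphi \otimes d\varphi \otimes v(x,t)).
$$
Then $D(\bar{z}) = \cD\gamma + a$, so by \eqref{EQ:loop},
\begin{equation}\label{EQ:level}
p(\bar{z}) = P(\gamma) - s^2.
\end{equation}

A \textit{profile} is a smooth function or section $\Phi(x,t,\delta)$ on $X \times \T \times [0,1]$ that does not depend on $t$ when $x \notin K$. For $\delta > 0$, it defines a smooth function or section on $X$,
$$
\Phi^\delta(x) = \Phi(x,\varphi(x)/\delta,\delta),
$$
where any value of $t$ is used outside $U$. We have
\begin{equation}\label{EQ:profile bounds}
\norme{\Phi^\delta}_{\cC^0} \leq C, \qquad \norme{\Phi^\delta}_{\cC^1} \leq C\delta^{-1}, \qquad \norme{\Phi^\delta}_{\cC^{0,1/2}} \leq C\delta^{-1/2}.
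\end{equation}

Let $\cA$ be the space of $G$-valued profiles $\Phi = \Phi_0 + \delta^2\Phi_1$, where $\Phi_0$ and $\Phi_1$ are profiles and $\Phi_0$ does not depend on $t$. The covariant derivative of $\Phi^\delta$ is obtained by applying $\tilde{\nabla} = \nabla + \delta^{-1}d\varphi \otimes \partial_t$ to $\Phi$. For $\Phi \in \cA$, the triple $\bj\Phi = (\Phi,\tilde{\nabla}\Phi,\tilde{\nabla}^2\Phi)$ extends smoothly to $\delta = 0$. It is thus a profile, and
\begin{equation}\label{EQ:jet}
j^2(\Phi^\delta) = (\bj\Phi)^\delta, \qquad \bj\Phi|_{\delta = 0} = \Big(j^2\Phi_0 + (0,0,d\varphi \otimes d\varphi \otimes \partial_t^2\Phi_1)\Big)\Big|_{\delta = 0}.
\end{equation}
The map $\bj$ is linear and commutes with multiplication by $\delta$. For example, $\bj(\gamma + \delta^2w)|_{\delta = 0} = \bar{z}$.

\subsection{The zero order term}

Given a constant $\Lambda > 0$, we set $\hat{\alpha} = \alpha + \Lambda\delta^2w \in \cA$. We define scalar second order operators on $X$, depending on $t \in \T$, and a function on $U \times \T$ by
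\begin{align*}
\cL_tu &= dp(\bar{z})\,j^2(u\alpha) + \Lambda u\,dF(\cD\gamma + a)\,a,\\
q &= dF(\cD\gamma + a)\,S_\gamma(d\varphi)\alpha_*.
\end{align*}
By (A1) and Lemma \ref{LEM:F}, $q > 0$. Neither $q$ nor the coefficients of $\cL_t$ depend on $t$ outside $K$. Let $u \in \cC^\infty(X)$, and let $y(x,t)$ be a smooth function that vanishes for $x \notin K$. Then \eqref{EQ:v} and \eqref{EQ:jet} give
\begin{equation}\label{EQ:linearisation}
dp(\bar{z})\,\bj\big(u\hat{\alpha} + \delta^2y\,\alpha_*\big)\big|_{\delta = 0} = \cL_tu + q\,\partial_t^2y.
\end{equation}

\begin{proposition}[Approximate step]\label{PRO:approx}
Let $Z \subset X$ be a compact set such that, at each point of $Z$, either $s \neq 0$ or $L_\gamma\alpha < 0$. If $\Lambda$ is large enough, then $\cL_t1 < 0$ on $Z$ for all $t$. For such a $\Lambda$, the sections $\gamma_\delta = (\gamma + \delta^2w)^\delta$ and $\alpha_\delta = \hat{\alpha}^\delta$ satisfy, as $\delta \to 0$,
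\begin{enumerate}
\item $j^2\gamma_\delta = \bar{z}^\delta + \mathrm{O}(\delta)$ and $\alpha_\delta = \alpha + \mathrm{O}(\delta)$,
\item $L_{\gamma_\delta}\alpha_\delta < 0$ on $Z$,
\item $P(\gamma_\delta) = P(\gamma) - s^2 + \mathrm{O}(\delta)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{EQ:loop},
$$
\cL_t1 \leq dp(\bar{z})\,j^2\alpha - \Lambda s^2.
$$
At a point where $s = 0$, we have $\bar{z} = j^2\gamma$ and the right-hand side equals $L_\gamma\alpha$. The open sets on which the right-hand side is negative therefore increase with $\Lambda$ and cover the compact set $Z \times \T$. One of them contains it.

Point 1 follows from \eqref{EQ:jet}, and point 3 from point 1 and \eqref{EQ:level}. Since $j^2\alpha_\delta$ is bounded, point 1 and \eqref{EQ:linearisation} give $L_{\gamma_\delta}\alpha_\delta = (\cL_t1)^\delta + \mathrm{O}(\delta)$. This proves point 2.
\end{proof}

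\subsection{Exact solutions}

We use the following standard fact. A scalar elliptic second order operator on $X$, with smooth coefficients, positive symbol and negative zero order coefficient, is a bijection from $\cC^{2,1/2}$ to $\cC^{0,1/2}$ and from $\cC^\infty$ to itself. It follows from the maximum principle, the Schauder estimates and the method of continuity \cite[Chapters 3 and 6]{GT}.

\begin{proposition}[Exact step]\label{PRO:exact}
Assume that $L_\gamma\alpha < 0$ on $X$ and that
\begin{equation}\label{EQ:elliptic}
dF(D(\bar{z}))\,S_\gamma(\xi)\alpha > 0 \quad \textrm{for all } (x,t) \textrm{ and all } \xi \neq 0.
\end{equation}
Then, for small $\delta$, there are smooth sections $\gamma_\delta$ and $\alpha_\delta$ that satisfy points 1 and 2 of Proposition \ref{PRO:approx} with $Z = X$, and
$$
P(\gamma_\delta) = P(\gamma) - s^2.
$$
\end{proposition}
\begin{proof}
Set $h = P(\gamma) - s^2$. We fix $\Lambda$ such that $\cL_t1 < 0$ on $X \times \T$, and we keep $\alpha_\delta = \hat{\alpha}^\delta$. The symbol of $\cL_t$ is the left-hand side of \eqref{EQ:elliptic}, so $\cL_t$ is elliptic. We proceed in four steps.\\

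\noindent\textbf{Step 1:} Solving the cell problem.

Let $e(x,t)$ be a smooth function that does not depend on $t$ when $x \notin K$. We claim that there are $u$ and $y$ as in \eqref{EQ:linearisation} such that
\begin{equation}\label{EQ:cell}
e + \cL_tu + q\,\partial_t^2y = 0.
\end{equation}
Denote by $\langle\,\cdot\,\rangle$ the mean over $\T$. Let $\nu = q^{-1}/\langle q^{-1}\rangle$ on $U$ and $\nu = 1$ outside $K$. These two definitions agree on $U\setminus K$. The operator $u \mapsto \langle\nu\,\cL_tu\rangle$ has a positive symbol and a negative zero order coefficient. So there is a smooth $u$ with
$$
\langle\nu\,(e + \cL_tu)\rangle = 0.
$$
Outside $K$, this says that $e + \cL_tu = 0$. On $U$, it says that $(e + \cL_tu)/q$ has zero mean. We take for $y$ the solution with zero mean of $\partial_t^2y = -(e + \cL_tu)/q$, extended by zero.\\

\noindent\textbf{Step 2:} Approximate solutions of any order.

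We show by induction on $l \geq 1$ that there are $\Phi_{(l)} \in \gamma + \delta^2w + \delta\cA$ and a profile $e_l$ such that
\begin{equation}\label{EQ:WKB}
p(\bj\Phi_{(l)}) = h + \delta^le_l.
\end{equation}
Note that every element of $\gamma + \delta^2w + \delta\cA$ is sent by $\bj$ to a profile equal to $\bar{z}$ at $\delta = 0$. For $l = 1$, we take $\Phi_{(1)} = \gamma + \delta^2w$ and use \eqref{EQ:level}. Given $\Phi_{(l)}$, we solve \eqref{EQ:cell} with $e = e_l|_{\delta = 0}$ and set
$$
\Phi_{(l+1)} = \Phi_{(l)} + \delta^l\big(u\hat{\alpha} + \delta^2y\,\alpha_*\big).
$$
By Taylor's formula and \eqref{EQ:linearisation}, and because $2l \geq l + 1$,
$$
p(\bj\Phi_{(l+1)}) = h + \delta^l\big(e + \cL_tu + q\,\partial_t^2y\big) + \delta^{l+1}e_{l+1} = h + \delta^{l+1}e_{l+1}
$$
for some profile $e_{l+1}$. This completes the induction.

We take $l = 11$ and set $\tilde{\gamma} = \Phi_{(11)}^\delta$. By \eqref{EQ:profile bounds} and \eqref{EQ:WKB},
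\begin{equation}\label{EQ:error}
j^2\tilde{\gamma} = \bar{z}^\delta + \mathrm{O}(\delta), \qquad \norme{P(\tilde{\gamma}) - h}_{\cC^{0,1/2}} \leq C\delta^{10}.
\end{equation}

\noindent\textbf{Step 3:} Bounding the inverse of the linearisation.

Let $M_\delta u = L_{\tilde{\gamma}}(u\alpha_\delta)$. The coefficients of this scalar operator come from profiles. By \eqref{EQ:linearisation} with $y = 0$, the values of these profiles at $\delta = 0$ are the coefficients of $\cL_t$. Hence, for small $\delta$, the operators $M_\delta$ are uniformly elliptic and $M_\delta1 \leq -c$ for some $c > 0$ independent of $\delta$. In particular $M_\delta$ is invertible, and the maximum principle gives
$$
\norme{u}_{\cC^0} \leq c^{-1}\norme{M_\delta u}_{\cC^0}.
$$
By \eqref{EQ:profile bounds}, when a ball of radius $\delta$ is rescaled to unit size, the coefficients of $\delta^2M_\delta$ are bounded in $\cC^1$. The interior Schauder estimates on these balls give
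\begin{equation}\label{EQ:inverse}
\norme{u}_{\cC^{2,1/2}} \leq C\delta^{-5/2}\left(\norme{u}_{\cC^0} + \norme{M_\delta u}_{\cC^{0,1/2}}\right) \leq C\delta^{-3}\norme{M_\delta u}_{\cC^{0,1/2}}.
\end{equation}

\noindent\textbf{Step 4:} The fixed point.

In this step $\norme{\cdot}$ is the $\cC^{2,1/2}$ norm. Let
$$
\mathcal{R}(u) = P(\tilde{\gamma} + u\alpha_\delta) - P(\tilde{\gamma}) - M_\delta u.
$$
For two functions $u_0$, $u_1$ and for $u_\vartheta = (1 - \vartheta)u_0 + \vartheta u_1$, we have
$$
\mathcal{R}(u_1) - \mathcal{R}(u_0) = \int_0^1\!\!\int_0^1 d^2p\big(j^2(\tilde{\gamma} + \tau u_\vartheta\alpha_\delta)\big)\Big(j^2(u_\vartheta\alpha_\delta),\,j^2((u_1 - u_0)\alpha_\delta)\Big) \, d\tau \, d\vartheta.
$$
Both $j^2\tilde{\gamma}$ and $j^2\alpha_\delta$ satisfy \eqref{EQ:profile bounds}. So if $\norme{u_0},\norme{u_1} \leq 1$, the three factors in the integrand are bounded in $\cC^{0,1/2}$ by $C\delta^{-1/2}$, $C\delta^{-1/2}\norme{u_\vartheta}$ and $C\delta^{-1/2}\norme{u_1 - u_0}$. Thus
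\begin{equation}\label{EQ:remainder}
\norme{\mathcal{R}(u_1) - \mathcal{R}(u_0)}_{\cC^{0,1/2}} \leq C\delta^{-2}\big(\norme{u_0} + \norme{u_1}\big)\norme{u_1 - u_0}.
\end{equation}
Consider the map
$$
u \longmapsto -M_\delta^{-1}\big(P(\tilde{\gamma}) - h + \mathcal{R}(u)\big)
$$
on the ball $\norme{u} \leq \delta^6$. By \eqref{EQ:inverse} and \eqref{EQ:remainder}, its Lipschitz constant is at most $C\delta$. By \eqref{EQ:error} and \eqref{EQ:inverse}, the image of $0$ has norm at most $C\delta^7$. For small $\delta$, it is therefore a contraction of the ball. If $u$ is its fixed point, then $\gamma_\delta = \tilde{\gamma} + u\alpha_\delta$ satisfies $P(\gamma_\delta) = h$.

We have $j^2\gamma_\delta = \bar{z}^\delta + \mathrm{O}(\delta)$, and point 2 follows as in Proposition \ref{PRO:approx}. Finally, $u \in \cC^{2,1/2}$ solves a scalar second order equation with smooth data. This equation is elliptic at $u$, by \eqref{EQ:elliptic} and point 1. So $u$ is smooth \cite[Lemma 17.16]{GT}.
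\end{proof}

\section{Existence of solutions}\label{SEC:existence}

\subsection{Proof of Theorem \ref{THEI:general}}

Let $(\gamma_i)$ be a sequence of solutions that is bounded in $\cC^2$ and tends to $0$ in $\cC^1$. By \eqref{EQ:D}, $\cD\gamma_i$ converges weakly to $\cD0$ in $L^2$. The $L^2$ sections with values in $\{F \geq 0\}$ form a closed convex set, which is therefore weakly closed. Hence $0$ is a sub-solution.

Conversely, assume that $P(0) \geq 0$. If $P(0)$ vanishes identically, the constant sequence $0$ works, so we exclude this case. We find a constant $R$ such that, for every small $\varepsilon > 0$, there is a smooth solution with $\abs{\gamma},\abs{\nabla\gamma} < \varepsilon$ and $\abs{\nabla^2\gamma} \leq R$.\\

\noindent\textbf{Step 1:} Choosing the constants.

Cover $X$ by $r$-charts $U_1,\ldots,U_m$. Choose smooth functions $\chi_i$, with compact support in $U_i$, such that $\sum \chi_i^2 = 1$. Let $h_* = 1 + \max P(0)$.

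For $R' > 0$, let $\mathcal{K}(R')$ be the compact set of all $z$ with $\abs{z_0},\abs{z_1} \leq r$ and $\abs{z_2} \leq R'$. Let $\rho(R')$ be the maximum of $\abs{d\varphi}^2\abs{v(z,s,t)}$ over all the charts $U_i$, all $z \in \mathcal{K}(R')$ above the support of $\chi_i$, all $s$ with $s^2 \leq h_*$, and all $t$. We set
$$
R_0 = 1, \qquad R_{i+1} = R_i + \rho(R_i) + 1, \qquad R = R_{2m}.
$$
By (A1), Lemma \ref{LEM:F} and compactness, there is $\varepsilon_* > 0$ such that
\begin{equation}\label{EQ:uniform}
dF(D(z))\,S_{z_0}(\xi)\alpha > 0 \quad \textrm{if } z \in \mathcal{K}(R),\ \xi \neq 0,\ \abs{\alpha - \alpha_*} < \varepsilon_*.
\end{equation}

Fix $\varepsilon \in (0,r)$. We shall construct pairs $(\gamma_i,\alpha_i)$, for $0 \leq i \leq 2m$, such that everywhere on $X$,
\begin{equation}\label{EQ:induction}
\abs{\gamma_i} < \varepsilon, \qquad \abs{\nabla\gamma_i} < \varepsilon, \qquad \abs{\nabla^2\gamma_i} \leq R_i, \qquad \abs{\alpha_i - \alpha_*} < \varepsilon_*.
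\end{equation}
Suppose that $(\gamma_{i-1},\alpha_{i-1})$ satisfies these bounds. Let $s$ be supported in the support of one of the functions $\chi_1,\ldots,\chi_m$, with $s^2 \leq h_*$. Then $\bar{z}$ takes its values in $\mathcal{K}(R_i - 1)$, so \eqref{EQ:elliptic} follows from \eqref{EQ:uniform}. Moreover, point 1 of Proposition \ref{PRO:approx} shows that either proposition, with $\delta$ small, produces a pair that satisfies \eqref{EQ:induction}.\\

\noindent\textbf{Step 2:} Making the sub-solution strict.

We use a device that is familiar in conformal geometry, see for example \cite{Yuan}. The compact set $Z_* = \{P(0) = 0\}$ is not all of $X$. Since $X$ is connected, a diffeomorphism moves the critical points of any Morse function into $X\setminus Z_*$. So there is a function $\phi$ with $d\phi \neq 0$ on $Z_*$. For $u = e^{\lambda\phi}$ and $\lambda$ large,
$$
L_0(u\alpha_*) = u\left(\lambda^2\,dF(\cD0)\,S_0(d\phi)\alpha_* + \mathrm{O}(\lambda)\right) > 0 \quad \textrm{on } Z_*.
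$$
Hence $P(\tau u\alpha_*) = P(0) + \tau L_0(u\alpha_*) + \mathrm{O}(\tau^2)$ is positive on $X$ for small $\tau > 0$. We set $\gamma_0 = \tau u\alpha_*$ and $\alpha_0 = \alpha_*$, with $\tau$ so small that \eqref{EQ:induction} holds and $0 < P(\gamma_0) \leq h_*$.\\

\noindent\textbf{Step 3:} Making the zero order term negative.

Let $\eta = \frac{1}{2}\min P(\gamma_0)$, and let
$$
Z_i = \{\chi_1^2 \geq 1/m\} \cup \cdots \cup \{\chi_i^2 \geq 1/m\},
$$
so that $Z_0 = \emptyset$ and $Z_m = X$. For $i = 1,\ldots,m$, we apply Proposition \ref{PRO:approx} to $(\gamma_{i-1},\alpha_{i-1})$ in the chart $U_i$, with $s = \sqrt{\eta}\,\chi_i$ and $Z = Z_i$. Its hypothesis holds by induction, because a point of $Z_i$ either lies in $Z_{i-1}$ or satisfies $\chi_i \neq 0$. We choose $\delta$ so small that the error in point 3 is less than $\eta/m$. We obtain
$$
L_{\gamma_m}\alpha_m < 0 \textrm{ on } X, \qquad \abs{P(\gamma_m) - P(\gamma_0) + \eta} < \eta.
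$$
In particular, the smooth function $h = P(\gamma_m)$ satisfies $0 < h \leq h_*$.\\

\noindent\textbf{Step 4:} Conclusion.

For $i = 1,\ldots,m$, we apply Proposition \ref{PRO:exact} to $(\gamma_{m+i-1},\alpha_{m+i-1})$ in the chart $U_i$, with $s = \sqrt{h}\,\chi_i$. Each application preserves the inequality $L_\gamma\alpha < 0$ on $X$, and
$$
P(\gamma_{m+i}) = h\,(1 - \chi_1^2 - \cdots - \chi_i^2).
$$
Thus $P(\gamma_{2m}) = 0$, and $\gamma_{2m}$ satisfies the required bounds by \eqref{EQ:induction}. \qed

\subsection{Proof of Theorem \ref{THEI:sigma}}

Upper signs refer to the $k$-positive case and lower signs to the $k$-negative case. Let $E = G = \End_S(TX,g_0)$ be the bundle of $g_0$-symmetric endomorphisms. Let $\Gamma$ be the set of positive definite ones, and $\II = \Id$.\\

\noindent\textbf{Step 1:} The hypersurfaces.

Let
$$
H_x = \{A \in \Gamma_k \mid \sigma_k(A) = f(x)\}, \qquad H_x^+ = \{A \in \Gamma_k \mid \sigma_k(A) \geq f(x)\}.
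$$
We use the following facts from \cite{Gar}\cite{CNS}. The set $\Gamma_k$ is an open convex cone on whose boundary $\sigma_k$ vanishes. For $A \in \Gamma_k$, the gradient of $\sigma_k$ at $A$ is positive definite. For such an $A$ and any symmetric $B$, we have $\sigma_k(A + tB) = \sigma_k(A)\prod_i (1 + t\mu_i)$ with real numbers $\mu_i$.

It follows that $d^2\log\sigma_k(A)(B,B) = -\sum_i \mu_i^2$. If this vanishes, then $\sigma_k$ is constant on $A + \R B$, so this line stays in $\Gamma_k$. As $k \geq 2$, we have $\Gamma_k \subset \{\abs{A} < \tr A\}$, which contains no line. Hence $B = 0$, and the Hessian of $\log\sigma_k$ is negative definite on $\Gamma_k$. So $\bH$ satisfies Definition \ref{DEF:H}.\\

\noindent\textbf{Step 2:} The operator.

Every metric can be written uniquely as $g_\gamma = g_0(e^\gamma\,\cdot,\cdot)$ with $\gamma$ a section of $G$. Define
$$
\cD\gamma = \pm\,e^{-\gamma/2}\,(g_0^{-1}A_{g_\gamma})\,e^{-\gamma/2}.
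$$
This section of $E$ is conjugate to $\pm g_\gamma^{-1}A_{g_\gamma}$. The Ricci tensor is affine in the second derivatives of the metric, with leading coefficients that depend only on the metric. So $\cD$ has the form \eqref{EQ:D}.

Let $\alpha_* = \mp\Id$, so that $g_{\gamma + u\alpha_*} = e^{\mp u}g_\gamma$. We identify vectors and covectors using $g_0$. The formula
$$
A_{e^{2\phi}g} = A_g - \nabla^2\phi + d\phi \otimes d\phi - \tfrac{1}{2}\abs{d\phi}^2g
$$
gives $S_\gamma(\xi)\alpha_* = \frac{1}{2}(e^{-\gamma/2}\xi) \otimes (e^{-\gamma/2}\xi)$. This endomorphism is non-zero and semi-positive when $\xi \neq 0$, which proves (A1).

Let $\abs{\xi} = 1$. Since $n \geq 3$, there is a symmetric $\beta \neq 0$ with $\tr\,\beta = 0$ and $\beta\xi = 0$. The symbol of the linearised Ricci tensor at $g_0$ is
$$
\beta \longmapsto \tfrac{1}{2}\big(\xi \otimes \beta\xi + \beta\xi \otimes \xi - \beta - (\tr\,\beta)\,\xi \otimes \xi\big).
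$$
For our $\beta$, it gives the trace-free tensor $-\beta/2$. Hence $S_0(\xi)\beta = \mp\frac{1}{2(n-2)}\beta$, which is not a multiple of $\xi \otimes \xi$. This proves (A2).\\

\noindent\textbf{Step 3:} Conclusion.

The section $0$ is a sub-solution exactly when $f$ is at most the $\sigma_k$-curvature of $g_0$. So point 2 is Theorem \ref{THEI:general}.

Replacing $g_0$ by $cg_0$ multiplies its $\sigma_k$-curvature by $c^{-k}$ and does not change its path component. To prove point 1, we may therefore assume that $0$ is a sub-solution. Let $(\gamma_i)$ be given by Theorem \ref{THEI:general}. By \eqref{EQ:D},
$$
\cD(\tau\gamma_i) - \big((1 - \tau)\,\cD0 + \tau\,\cD\gamma_i\big) \longrightarrow 0
$$
uniformly on $X$ and for $\tau \in [0,1]$. The convex combinations stay in a compact part of $\{F \geq 0\}$, which is contained in the open set $\Gamma_k$. For large $i$, the path $g_{\tau\gamma_i}$ thus consists of $k$-positive, respectively $k$-negative, metrics. \qed

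\subsection{Proof of Theorem \ref{THEI:quat}}

Let $I$, $J$ be anticommuting complex structures of the hypercomplex structure. Bidegrees refer to $I$. We recall the conventions, see \cite{AV}\cite{DS}\cite{FG}.

The map $\cJ\eta = J^{-1}\bar{\eta}$ is an antilinear automorphism of the algebra $\Lambda^{*,0}$, with $\cJ^2 = (-1)^l$ on $\Lambda^{l,0}$. The operator $\partial_J = \cJ\partial\cJ^{-1}$ squares to zero and anticommutes with $\partial$. Hence $\partial\partial_J$ commutes with $\cJ$. It therefore preserves the forms of even degree fixed by $\cJ$, whose bundles we denote by $\Lambda_\R^{2l,0}$. Its symbol at a real covector $\xi$ is the wedge product with $\zeta \wedge \cJ\zeta$, where $\zeta = \xi^{1,0}$.

A hyperhermitian metric is a $(2,0)$-form that can be written at each point as $\sum_{i=1}^n \theta_i$, where $\theta_i = e_i \wedge \cJ e_i$ and the $e_i$, $\cJ e_i$ form a basis of $\Lambda^{1,0}$. We only use bases that give $\Omega_0$ in this way. The first vector $e_1$ can be any unit vector. We set $\hat{\theta}_i = \bigwedge_{l \neq i} \theta_l$.\\

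\noindent\textbf{Step 1:} The hypersurfaces.

Let $E = \Lambda_\R^{2n-2,0}$. The map that sends $\Psi$ to the quadratic form
$$
\zeta \longmapsto \frac{n\,\Psi \wedge \zeta \wedge \cJ\zeta}{\Omega_0^n}
$$
identifies $E$ with the bundle of quaternionic Hermitian forms on $\Lambda^{1,0}$. In a suitable basis, $\Psi = (n-1)!\sum_i \mu_i\hat{\theta}_i$, where the $\mu_i$ are the eigenvalues of this form. Let $\Gamma$ be the set where all the $\mu_i$ are positive, let $\II = \Omega_0^{n-1}$, and let $\det\Psi = \prod_i \mu_i$.

The map $\Omega \mapsto \Omega^{n-1}$ is a diffeomorphism from the bundle of hyperhermitian metrics onto $\Gamma$. It sends $\sum_i \lambda_i\theta_i$ to the form with eigenvalues $\mu_i = \prod_{l \neq i} \lambda_l$. Therefore
$$
\det(\Omega^{n-1}) = \left(\Omega^n/\Omega_0^n\right)^{n-1}.
$$
We set
$$
H_x = \{\Psi \in \Gamma_x \mid \det\Psi = e^{(n-1)(f(x) + b)}\}.
$$
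The function $\det^4$ is the determinant of the underlying real symmetric matrix of size $4n$. So, on $\Gamma_x$, the Hessian of $\log\det$ is negative definite and its differential is positive on $\overline{\Gamma_x}\setminus\{0\}$. Hence $\bH$ satisfies Definition \ref{DEF:H}. Since $f + b \leq 0$, we have $\Omega_0^{n-1} \in H_x^+$ for all $x$.\\

\noindent\textbf{Step 2:} The case $n \geq 3$.

Let
$$
G = \Lambda_\R^{2n-4,0}, \qquad \cD\gamma = \Omega_0^{n-1} + \partial\partial_J\gamma, \qquad \alpha_* = \Omega_0^{n-2}.
$$
If $\xi^{1,0} = e_1$, then
$$
S_\gamma(\xi)\alpha_* = (n-2)!\sum_{i \geq 2} \hat{\theta}_i, \qquad S_\gamma(\xi)(\theta_3 \wedge \cdots \wedge \theta_n) = \hat{\theta}_2.
$$
The first form lies in $\overline{\Gamma_x}\setminus\{0\}$, and the two are independent because $n \geq 3$. So (A1) and (A2) hold. Theorem \ref{THEI:general} gives a solution $\gamma$, and we define $\Omega$ by $\Omega^{n-1} = \cD\gamma$. Note that $\partial\Omega^{n-1} = \partial\Omega_0^{n-1}$ and $\partial_J\Omega^{n-1} = \partial_J\Omega_0^{n-1}$.\\

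\noindent\textbf{Step 3:} The case $n = 2$.

Let $G = \R \oplus (TX \otimes_\R \Lambda^{1,0})$. For $\gamma = (u,\kappa)$, let $\eta$ be the $(1,0)$-form obtained by contracting the first two indices of $\nabla\kappa$. We set
$$
\cD\gamma = \Omega_0 + \partial\partial_Ju + \partial\eta + \cJ\partial\eta, \qquad \alpha_* = (1,0).
$$
This is a section of $E$. Since $\cJ\partial\eta = \partial_J\cJ\eta$, the difference $\cD\gamma - \Omega_0$ is the sum of a $\partial$-exact and a $\partial_J$-exact form. In particular it is $\partial\partial_J$-closed. If $\xi^{1,0} = e_1$ and $V$ is a vector with $\xi(V) = 1$, then
$$
S_\gamma(\xi)\alpha_* = \theta_1 = \hat{\theta}_2, \qquad S_\gamma(\xi)(0,V \otimes e_2) = e_1 \wedge e_2 + \cJ e_1 \wedge \cJ e_2.
$$
So (A1) and (A2) hold again, and we take $\Omega = \cD\gamma$ with $\gamma$ given by Theorem \ref{THEI:general}. \qed

\begin{proposition}\label{PRO:SL}
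Let $X$ be a compact connected hypercomplex manifold with Obata holonomy in $\mathrm{SL}(n,\mathbb{H})$.
\begin{enumerate}
\item If $n \geq 2$, then $X$ has a quaternionic Gauduchon metric that is Chern--Ricci flat for every complex structure of the hypercomplex structure.
\item If $n \geq 3$ and $X$ has a quaternionic balanced metric, for instance an HKT metric, then it has one that is balanced, Chern--Ricci flat and Bismut--Ricci flat for all these complex structures.
\end{enumerate}
\end{proposition}
\begin{proof}
For any hyperhermitian metric $\Omega_0$, the holonomy assumption provides a holomorphic $(2n,0)$-form $\Theta = e^f\Omega_0^n$ with $f$ real \cite{AV}. It also implies that a quaternionic Gauduchon metric exists \cite[Proposition 16]{GLV}. We take $\Omega_0$ quaternionic Gauduchon for point 1 and quaternionic balanced for point 2. Theorem \ref{THEI:quat} gives a metric $\Omega$ of the same kind with $\Omega^n = e^b\Theta$.

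Define $(1,0)$-forms by $\partial\bar{\Omega}^n = \alpha_\Omega \wedge \bar{\Omega}^n$ and $\partial\Omega^{n-1} = \beta_\Omega \wedge \Omega^{n-1}$. By \cite[Section 2]{FG}, for each complex structure $L$ of the hypercomplex structure, the Lee form is $2\,\mathrm{Re}(\alpha_\Omega + \beta_\Omega)$, the Chern--Ricci form is $2\,dL\,\mathrm{Re}\,\alpha_\Omega$, and the Bismut--Ricci form is $-2\,dL\,\mathrm{Re}\,\beta_\Omega$. Here $\alpha_\Omega = 0$ because $\Theta$ is holomorphic. In point 2 we also have $\beta_\Omega = 0$.
\end{proof}

\end{document}
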